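\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\allowdisplaybreaks

\title{Sharp convergence rates for finite difference approximations\\
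of nondegenerate Bellman equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the standard monotone finite difference scheme, with mesh size $h$ and time
step of order $h^2$, for uniformly parabolic Bellman equations
$\partial_tu=\sup_\nu(L^\nu u+f^\nu)$ with variable coefficients and an arbitrary set
of controls. If the data are of class $C^q$ with $0<q<2$, we prove that the error in the
maximum norm is $O(h^q)$. For $C^{1,1}$ data it is $O(h^2\log\frac1h)$. All these
exponents are optimal, and some logarithmic factor is necessary in the last case. For the
elliptic Dirichlet problem with Lipschitz coefficients we obtain the optimal rate $h$,
in place of Krylov's $h^{2/3}$.

The proof rests on two Schauder estimates which are uniform in $h$. The first one is a
$C^{2+\alpha}$ estimate for the discrete Bellman equation. The second one controls averaged
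third and fourth differences of a supersolution by potentials of its defect. Together
they show that averaging with a heavy-tailed kernel carries supersolutions of the PDE
to approximate supersolutions of the scheme, and conversely.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this article is the accuracy of monotone finite difference schemes for
Bellman equations, the fully nonlinear PDEs satisfied by value functions of controlled
diffusions. The standard scheme is consistent to order $h^2$. However, even for smooth
data the solution need not have three derivatives, and the true order of convergence has
been an open problem since Krylov's first error bounds \cite{K97}, \cite{K00}. To our
knowledge, the best general bounds for variable coefficients are $h^{1/2}$
\cite{K05} and, in the uniformly elliptic case, $h^{2/3}$ \cite{K14}. We determine the
optimal exponent for uniformly elliptic operators.

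We follow the idea by which Funaki and Sethuraman \cite{FS} obtained Schauder estimates
for quasilinear lattice equations. One regards the nonlinear discrete equation as a linear
one with rough coefficients to get a first regularity estimate. One then freezes the
coefficients and improves this estimate scale by scale, stopping at a fixed multiple of the
mesh size. We carry this out for Bellman equations, and combine the outcome with a new
way of smoothing supersolutions.

\subsection{Bellman equations}\label{sec:1.1}

For $X=(t,x)\in\R\times\R^n$, set $|X|=\max\{|t|^{1/2},|x_1|,\dots,|x_n|\}$ and
$Q_r(X)=\{Y;|Y-X|\le r\}$. We write $Q_r$ if the center is the origin. The spatial component
of $Y$ is denoted by $y$, and $D$ is the spatial gradient. Define
\begin{align*}
\|F\|_q&=\sup|F|+\sup_{X\ne Y}\frac{|F(Y)-F(X)|}{|Y-X|^q}, && 0<q\le1,\\
\|F\|_q&=\sup|F|+\sup|DF|+\sup_{X\ne Y}\frac{|F(Y)-F(X)-DF(X)\cdot(y-x)|}{|Y-X|^q}, && 1<q\le2.
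\end{align*}
Thus $q=1$ corresponds to functions which are Lipschitz in $x$ and $\frac12$-H\"older in $t$,
and $q=2$ to functions which are $C^{1,1}$ in $x$ and Lipschitz in $t$.

Let $\La\subset\Z^n\setminus\{0\}$ be a finite set containing the unit vectors
$e_1,\dots,e_n$. For $\nu$ in an arbitrary nonempty set of controls, let
\begin{equation}\label{eq:L}
L^\nu u=\sum_{e\in\La}a_e^\nu\,(e\cdot D)^2u+b^\nu\cdot Du-c^\nu u .
\end{equation}
The coefficients and the functions $f^\nu$ are given on $\R^{n+1}$. We assume, for some
$q\in(0,2]$ and all $\nu$:
\begin{itemize}
\item[(A.1)] (nondegeneracy) \quad $a_e^\nu\ge0$, \ $a^\nu_{e_i}\ge c_->0$ for $1\le i\le n$, \ $c^\nu\ge0$;
\item[(A.2)] (regularity) \quad $\|a_e^\nu\|_q,\ \|b^\nu\|_q,\ \|c^\nu\|_q,\ \|f^\nu\|_q\le A<\infty$.
\end{itemize}
Every uniformly elliptic family with coefficients bounded in $\|\cdot\|_q$ can be put in
this form; cf.\ \cite{MW}, \cite{KT}. Indeed, a positive definite matrix lies in the
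interior of the cone spanned by finitely many $e\otimes e$, $e\in\Z^n$. Apply this to the
diffusion matrix minus $c_-I$, and use a partition of unity on a compact set of matrices.
Then the $a_e$ become smooth functions of the diffusion matrix.

We treat two problems. The Cauchy problem is
\begin{equation}\tag{C}
\partial_tu=\sup_\nu\,(L^\nu u+f^\nu)\quad\text{in }\Om:=(0,\infty)\times\R^n,\qquad u(0,\cdot)=g,
\end{equation}
where $\|g\|_q\le A$. The Dirichlet problem is
\begin{equation}\tag{D}
\sup_\nu\,(L^\nu u+f^\nu)=0\quad\text{in }\cO,\qquad u=g\quad\text{on }\partial\cO .
\end{equation}
For (D), $\cO$ is a smooth bounded domain, the data do not depend on $t$, $q\le1$, and $g$
is defined on $\R^n$ with $\|g\|_2\le A$. We then put $\Om:=\R\times\cO$ and regard
functions of $x$ as stationary functions of $X$. Each problem has a unique bounded
continuous solution $u$, which is classical in $\Om$; see Corollary \ref{cor:reg}.

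\subsection{Discrete Bellman equations}

Let $\GG_h=h^2\Z\times h\Z^n$. A time step equal to any other fixed multiple of $h^2$
reduces to this one by rescaling time. Define
\begin{gather*}
\de_0w=\frac{w(t,x)-w(t-h^2,x)}{h^2},\qquad \de_iw=\frac{w(t,x+he_i)-w(t,x)}h,\\
\nabla_iw=\frac{w(t,x+he_i)-w(t,x-he_i)}{2h},\qquad
\De_ew=\frac{w(t,x+he)-2w(t,x)+w(t,x-he)}{h^2},
\end{gather*}
and
$$
\cL_h^\nu=\de_0-\sum_{e\in\La}a_e^\nu\De_e-b^\nu\cdot\nabla+c^\nu .
$$
The approximate solution $u^h$ is the bounded solution of the implicit scheme
\begin{equation}\label{eq:scheme}
\inf_\nu\,(\cL_h^\nu u^h-f^\nu)=0\quad\text{on }\GG_h\cap\Om,\qquad u^h=g\quad\text{on }\GG_h\setminus\Om,
\end{equation}
stationary in the case (D). If $hA\le c_-$, the scheme is monotone. For small $h$ it has a
unique solution, and bounded sub- and supersolutions obey the comparison principle;
cf.\ \cite{K05}, \cite{KT}.

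For $\beta=(\beta_0,\dots,\beta_n)$, put $\de^\beta=\de_0^{\beta_0}\cdots\de_n^{\beta_n}$ and
$|\beta|=2\beta_0+\beta_1+\dots+\beta_n$, and let $\partial^\beta$ be the corresponding
derivative. Note that $\nabla_i$ is an average of two translates of $\de_i$, and that $\De_e$
is a fixed linear combination of translates of the $\de_i\de_j$, $1\le i,j\le n$. We also
allow $h=0$. Then $\GG_0=\R^{n+1}$, differences mean derivatives,
$\cL_0^\nu=\partial_t-L^\nu$ and $u^0=u$.

We fix $T>0$ and write $\Om_T=\Om\cap\{t\le T\}$ for (C) and $\Om_T=\Om$ for (D). Unless
stated otherwise, the positive constants $C,c_0,h_0$ depend only on $n,\La,c_-,A,q$, and on
$T$ or $\cO$.

\subsection{Relation between the nonlinear equations and linear inequalities}\label{sec:1.3}

A function $w$ is a supersolution of \eqref{eq:scheme} if and only if each of its defects
\begin{equation}\label{eq:defect}
\ga^\nu:=\cL_h^\nu w-f^\nu
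\end{equation}
is nonnegative. Suppose that we have an averaging operator which is close to the identity
and does not depend on $\nu$. Suppose that it turns supersolutions for each linear operator
$\cL_0^\nu$ into approximate supersolutions for $\cL_h^\nu$, and conversely. Then the comparison
principle bounds $u-u^h$ from both sides. This strategy is due to Krylov \cite{K97}, who
used a mollifier with compact support. The rate depends on the choice of the operator.

\subsection{Overview of the main results}

Put
\begin{equation}\label{eq:omega}
\om(h)=h^q\quad(0<q<2),\qquad \om(h)=h^2\log\tfrac1h\quad(q=2).
\end{equation}
Our main result, Theorem \ref{thm:main}, is the estimate
\begin{equation}\label{eq:main}
|u^h-u|\le C\om(h)\quad\text{on }\GG_h\cap\Om_T,\qquad 0<h\le h_0,
\end{equation}
for (C) with $0<q\le2$ and for (D) with $0<q\le1$. The constants do not depend on the set of
controls, and nothing is assumed about the optimal control or its switching set.

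In particular, Lipschitz data give the rate $h$ for both problems. The same holds with upwind
differences for the drift; see Remark \ref{rem:upwind}. For (C) with $C^{1,1}$ data, the
scheme attains its formal order two up to a logarithm.

Section \ref{sec:6} shows that none of the exponents can be increased. For $q=2$, we
construct data, bounded in $\|\cdot\|_2$, for which the error is at least
$c_0h^2(\log\frac1h)^{1/2}$. Along the way we prove an interior $C^{2+\alpha}$ estimate for
\eqref{eq:scheme}, uniform in $h$, which needs only H\"older continuous coefficients; see
Theorem \ref{thm:schauder}.

\subsection{Methods and contents of the article}

We first explain the mechanism informally, for constant coefficients. Mollifying a $C^{1,1}$
function $w$ at scale $r$ changes it by $O(r^2)$ and leaves a truncation error $O(h^2/r^2)$.
Balancing the two cannot give more than the rate $h$. This argument discards the mollified defect,
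using only that it is nonnegative. But $w$ is a heat potential of $\ga^\nu$, up to a regular
term. Hence the truncation error at $X$ is essentially bounded by
$$
Ch^2\int(r+|Y-X|)^{-n-4}\,\ga^\nu(Y)\,dY .
$$
Now take $r=Kh$, and let the averaging kernel itself have the tail $r^2(r+|Y-X|)^{-n-4}$.
For a large constant $K$, the averaged defect absorbs the truncation error, for all $\nu$ at
once. The only price is the second moment of the kernel, which is of order $h^2\log\frac1h$.

Section \ref{sec:2} contains the $C^{2+\alpha}$ estimate. Its plan is that of Sections 3 and 4
of \cite{FS}: a Bernstein estimate, comparison with a frozen equation, and an iteration
which stops at the mesh scale. Section \ref{sec:3} gives barriers and the resulting bounds near
the parabolic boundary. In Section \ref{sec:4} we estimate third and fourth differences by
potentials of the defect, for variable coefficients. Section \ref{sec:5} constructs the
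averaging operator and proves \eqref{eq:main}. The examples are in Section \ref{sec:6}.

\subsection{Further comments}

Convergence without a rate was proved in \cite{BS} and \cite{KT}. For Lipschitz data and
time step $\tau$, Krylov \cite{K05} obtained the bound $\tau^{1/4}+h^{1/2}$; see \cite{DK07} for
cylindrical domains and \cite{DK06} for sharper results with constant coefficients. These
papers allow degenerate operators. For those, the exponent $\frac12$ is already optimal for the
upwind approximation of a transport equation, so \eqref{eq:main} needs nondegeneracy.
Barles and Jakobsen \cite{BJ} treat general monotone schemes, with a smaller exponent on one
side. The rate $h^{2/3}$ of \cite{K14} concerns (D) with Lipschitz coefficients.

For nonconvex equations, Caffarelli and Souganidis \cite{CS} proved an algebraic rate with an
unspecified exponent. For finite elements and finitely many controls, quasi-optimal bounds
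based on quasi-variational inequalities are stated in \cite{BH}. We refer to \cite{NSZ} for a survey.

Discrete $C^{2+\alpha}$ estimates for concave elliptic difference equations with smooth
nonlinearities are due to Holtby \cite{H}. In Section \ref{sec:2}, approximation by
polynomials in the maximum norm follows Safonov \cite{S}, and the use of compactness above the
microscopic scale follows Avellaneda and Lin \cite{AL}. The only deep result which we quote is
the Evans--Krylov theorem.

We do not determine the exact power of the logarithm for $q=2$, which lies between $\frac12$
and $1$. Nor do we treat second order boundary conditions for (D), or time steps which are
not comparable to $h^2$.

\section{Schauder estimate for the discrete Bellman equation}\label{sec:2}

We state the estimate first. Section \ref{sec:2.1} deals with constant coefficients, and the
proof is completed in Section \ref{sec:2.2}. In this section $h>0$, and functions are defined
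at the lattice points of a cylinder $Q$. We say that a function solves an equation in $Q$ if the
equation holds at each lattice point whose stencil is contained in $Q$.

Let $\cP$ be the space spanned by $1,x_i,x_ix_j$ and $t$. For $P\in\cP$, $Z\in\GG_h$ and $r\ge h$,
Lagrange interpolation gives
\begin{equation}\label{eq:poly}
|\partial^\beta P(Z)|\le Cr^{-|\beta|}\max_{\GG_h\cap Q_r(Z)}|P|.
\end{equation}

\begin{thm}\label{thm:schauder}
(cf.\ Theorem 4.1 of \cite{FS})
There is $\alpha\in(0,q\wedge1)$ with the following property. Let $h\le R\le1$, $M\ge1$ and
$X\in\R^{n+1}$. Suppose that $\inf_\nu(\cL_h^\nu w-f^\nu)=0$ and $|w-\ell|\le MR^2$ in
$Q_{4R}(X)$, where $\ell$ is an affine function of the space variable with $|\ell(x)|+|D\ell|\le M$.
Then there is $P\in\cP$ such that, for $|\beta|\le2$ and $Y\in\GG_h\cap Q_R(X)$,
$$
|\partial^\beta P(X)|\le CM,\qquad
|\de^\beta(w-P)(Y)|\le CMR^{-\alpha}(h+|Y-X|)^{2+\alpha-|\beta|}.
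$$
\end{thm}

\subsection{Interior estimates for constant coefficients}\label{sec:2.1}

Consider
\begin{equation}\label{eq:frozen}
\inf_\nu\,(\cH^\nu v+k^\nu)=0,\qquad \cH^\nu=\de_0-\sum_{e\in\La}a_e^\nu\De_e,
\end{equation}
where $a_e^\nu\in[0,A]$ are constants with $a_{e_i}^\nu\ge c_-$, and $\{k^\nu\}$ is a bounded
family of constants. No estimate below depends on the size of the $k^\nu$. We replace the set of
pairs $(a^\nu,k^\nu)$ by its closure, so that the infimum is attained.

\begin{lem}\label{lem:lip}
(cf.\ Lemmas 3.1 and 3.2 of \cite{FS})
Let $v$ solve \eqref{eq:frozen} in $Q_r$, with $\inf_\nu k^\nu=0$ and $|v|\le1$. Then
$|v(X)-v(Y)|\le C|X-Y|/r$ for all lattice points $X,Y\in Q_{r/2}$.
\end{lem}

\begin{proof}
We may assume that $r/h$ is large and, replacing $(v,k^\nu)$ by $(\frac{v+1}2,\frac{k^\nu}2)$,
that $0\le v\le1$.

{\it Step 1.} At each point choose a minimizing control. This defines a linear operator with
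variable coefficients, of the form $\cH F(X)=\sum_Zm_Z(X)\{F(X)-F(X+Z)\}$ with $m_Z\ge0$. We have
$\cH(F_1F_2)=F_1\cH F_2+F_2\cH F_1-\cG(F_1,F_2)$, where
$$
\cG(F_1,F_2)(X)=\sum_Zm_Z(X)\{F_1(X+Z)-F_1(X)\}\{F_2(X+Z)-F_2(X)\}.
$$
Write $\cG(F)=\cG(F,F)$. Since $k^\nu\ge0$, we have $\cH v\le0$. Thus $U=2-v^2\in[1,2]$
satisfies $\cH U\ge\cG(v)$ and $\cG(U)\le4\cG(v)$.

Fix $i$ and a sign, and put $p(t,x)=h^{-1}\{v(t,x)-v(t,x\pm he_i)\}$. A translate of $v$ is a
supersolution for every control, so $\cH p\le0$. Also, $c_-p^2\le\cG(v)$.

{\it Step 2.} Let $X^*=(t^*,x^*)$ maximize $(\frac34r-|X|)p(X)$ over $Q_{3r/4}$, and let
$\rho=\frac34r-|X^*|$. We claim that $\rho\,p(X^*)\le C$. Since $p\le1/h$, we may assume that $p(X^*)>0$
and that $\rho/h$ is large. On $Q_{\rho/2}(X^*)$ we have $p\le2p(X^*)$. Set
$$
\xi=1+64\rho^{-2}(|x-x^*|^2+|t-t^*|).
$$
The ratio $p/(U\xi)$ is at least $\frac12p(X^*)$ at $X^*$, and at most $\frac25p(X^*)$ on
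$Q_{\rho/2}(X^*)\setminus Q_{\rho/4}(X^*)$. Its maximum $\lambda>0$ over $Q_{\rho/2}(X^*)$ is therefore
attained at some $X^\circ\in Q_{\rho/4}(X^*)$, and $p(X^\circ)\ge\frac12p(X^*)$. At $X^\circ$ we have
$\cH(p-\lambda U\xi)\ge0$, hence $\cH(U\xi)\le0$. By the product rule,
$$
\cG(v)\le\xi\,\cH U\le2|\cH\xi|+2\sqrt{\cG(v)\cG(\xi)}\quad\text{at }X^\circ .
$$
As $|\cH\xi|+\cG(\xi)\le C\rho^{-2}$, we get $\cG(v)(X^\circ)\le C\rho^{-2}$, and the claim follows.
Consequently $|\de_iv|\le C/r$ on $Q_{2r/3}$.

{\it Step 3.} Let $X'=(t',x')\in Q_{r/2}$ and $0<s\le r$. The function
$$
F=C_1r^{-1}\{s+s^{-1}|x-x'|^2+C_2s^{-1}(t-t')\}
$$
satisfies $\cH^\nu F\ge0$ for all $\nu$, if $C_2$ is large. Since $\inf k^\nu=0$, the function $v(X')+F$ is a
supersolution and $v(X')-F$ is a subsolution of \eqref{eq:frozen}. If $C_1$ is large, they
enclose $v$ on the parabolic boundary of $Q_{2r/3}\cap\{t\ge t'\}$, by Step 2. Hence they do so
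inside. Taking $x=x'$ and $s=\sqrt{t-t'}$ gives the estimate in time.
\end{proof}

We use the Evans--Krylov theorem \cite{E}, \cite{K82} in the following form; see \cite{W} for
viscosity solutions. Let $F$ be a convex, uniformly elliptic function on symmetric matrices
with $F(0)=0$. Let $v$ be a bounded continuous viscosity solution of $\partial_tv=F(D^2v)$ in the
interior of $Q_{1/2}$. Then, for some $P\in\cP$,
\begin{equation}\label{eq:EK}
|v(X)-P(X)|\le C\,|X|^{2+\alpha_0}\sup|v|,\qquad X\in Q_{1/4},
\end{equation}
where $\alpha_0\in(0,1)$ and $C$ depend only on $n$ and the ellipticity constants. From now on, fix
$0<\alpha<\alpha_0\wedge q$, and put
$$
E(v,Z,r)=\min_{P\in\cP}\ \max_{\GG_h\cap Q_r(Z)}|v-P|.
$$

\begin{lem}\label{lem:decay}
There are $\vartheta\in(0,\frac14)$ and $K_0\ge1$ such that, if $Z\in\GG_h$, $r\ge K_0h$ and $v$
solves \eqref{eq:frozen} in $Q_r(Z)$, then
$E(v,Z,\vartheta r)\le\frac12\vartheta^{2+\alpha}E(v,Z,r)$.
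\end{lem}

\begin{proof}
By scaling, let $Z=0$, $r=1$ and $E(v,0,1)=1$. Subtracting an element of $\cP$ from $v$
changes only the constants $k^\nu$, so we may assume $|v|\le1$. The maximum of
$v-9(|x|^2+|t|)$ and the minimum of $v+9(|x|^2+|t|)$ are attained in $Q_{1/2}$. The equation at
these two points shows that $k_*=\inf k^\nu$ satisfies $|k_*|\le C$. Replacing $v$ by $v+k_*t$,
we arrange that $\inf k^\nu=0$ and $|v|\le C$.

Take any sequence of such solutions with $h\to0$. By Lemma \ref{lem:lip}, a subsequence converges
uniformly on $Q_{1/2}$ to a continuous function $v_\infty$. The functions
$\R^\La\ni\xi\mapsto\sup_\nu(\sum_ea_e^\nu\xi_e-k^\nu)$ are convex, uniformly Lipschitz and vanish
at $0$. We may thus assume that they converge locally uniformly. By monotonicity and
consistency \cite{BS}, $v_\infty$ is a viscosity solution of an equation to which \eqref{eq:EK}
applies, with ellipticity constants determined by $c_-,A,\La$. Hence
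$\limsup E(v,0,\vartheta)\le C_3\vartheta^{2+\alpha_0}$ along the subsequence, where $C_3$ does not depend
on the sequence. Choose $\vartheta$ with $C_3\vartheta^{\alpha_0-\alpha}\le\frac14$. The existence of
$K_0$ follows by contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:schauder}}\label{sec:2.2}

The function $w-\ell$ solves the same equation with $f^\nu+L^\nu\ell$ in place of $f^\nu$. Divide it
by $MR^2$, move $X$ to the origin (translating the lattice), and dilate parabolically. We may then
assume that $R=M=1$ and $|w|\le1$ on $Q_4$, and that all data have $\alpha$-H\"older norms at most $C$ on $Q_4$.
We may also assume that the new mesh size $h$ is small, since otherwise $P=0$ will do. Put
$D_2=\sum_{|\beta|\le2}|\de^\beta w|$.

{\it Step 1.} Let $Z$ be a lattice point and $\rho\ge K_0h$, with $Q_{3\rho}(Z)\subset Q_3$. Set
$U=1+\max_{Q_{3\rho}(Z)}D_2$. For $K_0h\le r\le\rho$, the oscillations of $w$ and $\nabla w$ on $Q_r(Z)$
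are at most $CrU$. For $\nabla w$ in the time direction, this is seen by comparing $\nabla_iw$ with a
difference quotient of step comparable to $r$ and using $|\de_0w|\le U$. Therefore $w$ solves
\eqref{eq:frozen} in $Q_r(Z)$ up to an error $Cr^\alpha U$, if we take the constants
$$
a_e^\nu(Z)\qquad\text{and}\qquad k^\nu=(c^\nu w-b^\nu\cdot\nabla w-f^\nu)(Z).
$$
Let $v$ be the exact solution in $Q_r(Z)$ with the same boundary values as $w$. Comparison,
after adding a linear function of $t$, gives $|w-v|\le Cr^{2+\alpha}U$. By Lemma \ref{lem:decay},
$$
E(w,Z,\vartheta r)\le\tfrac12\vartheta^{2+\alpha}E(w,Z,r)+Cr^{2+\alpha}U .
$$
We iterate this, and use the monotonicity of $E$ in $r$ for the radii below $K_0h$. The result is
$$
E(w,Z,r)\le CHr^{2+\alpha}\quad(h\le r\le\rho),\qquad H:=\rho^{-2-\alpha}+U .
$$
Let $P_Z$ be an optimal polynomial for $r=h$. By \eqref{eq:poly}, optimal polynomials for two radii in
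$[r,2r]$ differ by at most $CHr^\alpha s^2$ on $Q_s(Z)$, for $s\ge r$. Summing over dyadic $r$, we get
\begin{equation}\label{eq:camp}
|w(Y)-P_Z(Y)|\le CH(h+|Y-Z|)^{2+\alpha},\qquad Y\in Q_\rho(Z).
\end{equation}

{\it Step 2.} From \eqref{eq:camp}, $|P_Z|\le C(1+\rho^{2+\alpha}U)$ on $Q_\rho(Z)$. Together with
\eqref{eq:poly}, and \eqref{eq:camp} at the neighbors of $Z$, this gives
\begin{equation}\label{eq:absorb}
D_2(Z)\le C\rho^{-2}+C\rho^\alpha U .
\end{equation}
Let $Z$ maximize $(3-|Z|)^2D_2(Z)$ over $Q_3$, and take $\rho=\eta(3-|Z|)$ with $\eta\le\frac16$. Then
$U\le1+4D_2(Z)$. Fix $\eta$ so small that the last term of \eqref{eq:absorb} can be absorbed. We obtain
$D_2(Z)\le C\rho^{-2}$ if $\rho\ge K_0h$. If $\rho<K_0h$, the same follows from $D_2\le Ch^{-2}$. Hence
$D_2\le C$ on $Q_2$.

{\it Step 3.} Now \eqref{eq:camp} holds with $\rho=\frac14$ and $H\le C$ for every lattice point $Z\in Q_1$,
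and $P_Z$ has bounded coefficients. Let $Z$ be a lattice point nearest to $0$, and take $P=P_Z$.
Let $Y\in Q_1$ and $s=h+|Y-Z|$. If $s\le\frac18$, then $|P_Y-P|\le Cs^{2+\alpha}$ on $Q_s(Y)$. By
\eqref{eq:poly} and \eqref{eq:camp},
$$
|\de^\beta(w-P)(Y)|\le|\de^\beta(w-P_Y)(Y)|+|\de^\beta(P_Y-P)(Y)|\le Cs^{2+\alpha-|\beta|}.
$$
For $s>\frac18$, this bound follows from Step 2. The theorem is proved. \qed

\section{Barriers and estimates near the parabolic boundary}\label{sec:3}

We construct barriers, and then apply Theorem \ref{thm:schauder} to $u^h$. The resulting
bounds deteriorate at a definite rate near the parabolic boundary.

In the case (D), there is a smooth function $\Psi$ on $\R^n$ with bounded derivatives such that
$\Psi>0$ in $\cO$, $\Psi=0$ and $D\Psi\ne0$ on $\partial\cO$, and
\begin{equation}\label{eq:Psi}
\sum_ea_e^\nu\De_e\Psi+b^\nu\cdot\nabla\Psi\le-1\quad\text{in }\cO,\qquad\text{for all }\nu\text{ and }0\le h\le h_0 .
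\end{equation}
To see this, take $\lambda$ large. The function $\Psi_1=C-e^{\lambda x_1}$ is a positive strict
supersolution for $h=0$ on $\overline\cO$. The function
$\Psi_2=1-e^{-\lambda\,{\rm dist}(x,\partial\cO)}$ is a strict supersolution near $\partial\cO$; extend it smoothly,
and positively in $\cO$. For large $N$, a multiple of a smooth concave regularization of
$\min\{\Psi_1,N\Psi_2\}$ satisfies \eqref{eq:Psi} for $h=0$ with $-2$ on the right, and hence for small $h$.

Define $d(X)=\sqrt t$ for (C), and $d(X)=\Psi(x)/\sup\sum_i|\partial_i\Psi|$ for (D). Then $d$ is
smooth in $\Om$, is $1$-Lipschitz with respect to $|X|$, and is comparable to the distance from the
parabolic boundary. In particular, $Q_{d(X)/2}(X)\subset\Om$.

\begin{lem}\label{lem:bdry}
For $0<h\le h_0$, we have $|u^h-g|\le C(d+h)^q$ on $\GG_h\cap\Om_{2T}$.
\end{lem}

\begin{proof}
For (C), let $g_s$ be the mollification of $g$ at scale $s\le1$ by an even kernel. Then
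$|g-g_s|\le Cs^q$ and $|\cL_h^\nu g_s-f^\nu|\le Cs^{q-2}$. Compare $u^h$ with
$g_s\pm C(s^q+s^{q-2}t)$, and take $s=\sqrt t\wedge1$. For (D), compare $u^h$ with $g\pm C(\Psi+Ch)$ and
recall that $q\le1$.
\end{proof}

\begin{lem}\label{lem:barrier}
Let $0\le h\le h_0$ and $h<r\le1$. There is a smooth function $\Theta_r$ such that $0\le\Theta_r\le1$
and $\cL_h^\nu\Theta_r\ge0$ in $\Om$ for all $\nu$. Moreover, for each $L\ge1$ there is $c(L)>0$, independent
of $r,h$ and $\nu$, such that $\cL_h^\nu\Theta_r\ge c(L)r^{-2}$ on $\Om\cap\{d\le Lr\}$.
\end{lem}

\begin{proof}
For (C), take $\Theta_r=1-e^{-t/r^2}$. By concavity, $\de_0\Theta_r\ge r^{-2}e^{-t/r^2}$.
For (D), take $\Theta_r=1-e^{-\Psi/r}$. We use \eqref{eq:Psi}, the monotonicity of the scheme, and the
inequality $1-e^{-s}\le s-c_0s^2$ for bounded $s$. They give
$$
\cL_h^\nu\Theta_r\ge e^{-\Psi/r}\Big(r^{-1}+c_0r^{-2}\sum_{i=1}^n|\de_i\Psi|^2\Big).
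$$
The last sum is bounded below in a fixed strip $\{d\le d_0\}$. This settles the case $Lr\le d_0$.
Otherwise, $r^{-1}\ge(d_0/L)r^{-2}$.
\end{proof}

\begin{cor}\label{cor:reg}
Problems {\rm(C)} and {\rm(D)} have unique bounded continuous solutions which are classical in $\Om$,
and Lemma \ref{lem:bdry} holds also for $h=0$. Let $0\le h\le h_0$, $X\in\Om_T$ and
$h<R\le\frac1{100}d(X)\wedge\frac1{10}$. Then, for $w=u^h$ and $M=CR^{-2}d(X)^q\ge1$, there is $P\in\cP$ such that
\begin{equation}\label{eq:taylor}
|\partial^\beta P(X)|\le M,\qquad|\de^\beta(w-P)(Y)|\le MR^{-\alpha}(h+|Y-X|)^{2+\alpha-|\beta|}
\end{equation}
for $|\beta|\le2$ and $Y\in\GG_h\cap Q_{10R}(X)$.
\end{cor}

\begin{proof}
Let $h>0$. Let $\ell$ be the Taylor polynomial of $g$ at $x$, of degree $0$ if $q\le1$ and of degree $1$ if
$q>1$. By Lemma \ref{lem:bdry}, $|u^h-\ell|\le Cd(X)^q$ on $Q_{d(X)/2}(X)$. Theorem
\ref{thm:schauder}, with $10R$ in place of $R$, gives \eqref{eq:taylor}.

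It follows that the $\de^\beta u^h$, $|\beta|\le2$, are locally bounded and locally equicontinuous in $\Om$.
Along a subsequence $h\to0$, $u^h$ converges to a classical solution which inherits all the bounds.
Uniqueness follows from the maximum principle.
\end{proof}

\section{Schauder estimate for the third and fourth differences}\label{sec:4}

This section concerns a single linear operator. After bounding the fundamental solution for constant
coefficients, we estimate averages of higher differences of a supersolution in terms of its
defect. Here $h\ge0$. We write $\lan F_1,F_2\ran=h^{n+2}\sum_{\GG_h}F_1F_2$ for $h>0$. For $h=0$, this means the
integral, or the pairing of a smooth function with a distribution.

\subsection{Estimates of the fundamental solution}

Let $\cH=\de_0-\sum_ea_e\De_e$, with constants $a_e\in[0,A]$ such that $a_{e_i}\ge c_-$. For $h>0$, the operator
$(1-h^2\sum_ea_e\De_e)^{-1}$ is the convolution with a probability measure on $h\Z^n$. Its powers define
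a function $G\ge0$ on $\GG_h$ which vanishes for $t<0$ and satisfies $\cH G=h^{-n-2}1_{\{0\}}$ and
$h^n\sum_xG(t,x)=1$ for $t\ge0$. For $h=0$, let $G$ be the heat kernel. In both cases
$z(Y)=\lan G(Y-\cdot),\cH z\ran$ for compactly supported $z$.

\begin{lem}\label{lem:green}
For every $\beta$, we have $|\de^\beta G(Y)|\le C_\beta(h+|Y|)^{-n-|\beta|}$ whenever $h+|Y|>0$.
\end{lem}

\begin{proof}
For $h=0$ this follows from the explicit formula. Let $h>0$. Since $G\le h^{-n}$, we may assume that
$r=\frac12|Y|$ is a large multiple of $h$. Then $\cH G=0$ in $Q_r(Y)$.

Let $Z$ maximize $(r-|Z-Y|)^{n+2}G(Z)$ over $Q_r(Y)$, and put $\rho=r-|Z-Y|$. We have
$G\le2^{n+2}G(Z)$ on $Q_{\rho/2}(Z)$. By Lemma \ref{lem:lip}, $G\ge\frac12G(Z)$ on $Q_{c_0\rho}(Z)$. Hence
$$
r^{n+2}G(Y)\le\rho^{n+2}G(Z)\le C\lan G,1_{Q_r(Y)}\ran\le Cr^2 .
$$
This is the case $\beta=0$. Spatial differences of $G$ solve the same equation, so they are bounded by
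repeated use of Lemma \ref{lem:lip}. Time differences are converted into spatial ones by the equation.
\end{proof}

For $r>h$, let $\cB_m(r)$ be the set of functions $\psi$ on $\GG_h$, smooth if $h=0$, which are supported in
$Q_r$ and satisfy $|\de^\beta\psi|\le r^{-n-2-|\beta|}$ for $|\beta|\le m$. For $\psi\in\cB_m(r)$, put
$\Gamma_\psi(Y)=\lan\psi,G(\cdot-Y)\ran$. Then
\begin{equation}\label{eq:Gamma}
|\de^\beta\Gamma_\psi(Y)|\le C_m(r+|Y|)^{-n-|\beta|},\qquad|\beta|\le m.
\end{equation}
Indeed, for $|Y|\le C_mr$ we put the differences on $\psi$ and use the mass of $G$. For larger $|Y|$ we put them
on $G$ and use Lemma \ref{lem:green}. The same holds on any translate of $\GG_h$.

\subsection{Estimate in terms of the defect}\label{sec:4.2}

Let $0<\e<\frac12$, $h\in\{0,\e\}$ and $\om=\om(\e)$. Put $K_1=16\max_{e\in\La}|e|$, and let $\kappa=0$ if $q\le1$ and
$\kappa=1$ if $q>1$. We fix a control and drop it from the notation.

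Let $K_1\e\le R\le\frac1{10}$ and $M\ge1$. Suppose that $w$ and $P$ satisfy \eqref{eq:taylor} at a point $X$, and that
$$
\ga:=\cL_hw-f\ge0\quad\text{on }\GG_h\cap Q_{9R}(X).
$$
We move $X$ to the origin, translating $\GG_h$ with it. Take a smooth $\zeta$ with $0\le\zeta\le1$, $\zeta=1$ on $Q_{R/4}$,
$\zeta=0$ outside $Q_{R/2}$, and $|\partial^\beta\zeta|\le C_\beta R^{-|\beta|}$. Define
\begin{gather*}
z=\zeta\,(w-P),\qquad I_k(r)=\lan(r+|Y|)^{-n-k},\zeta\ga\ran,\\
N_3(r)=\sup_{|\beta|=3,\ \psi\in\cB_3(r)}|\lan\psi,\de^\beta z\ran|,\qquad
N_4(r)=\sup_{|\beta|=4,\ \psi\in\cB_6(r)}|\lan\psi,\de^\beta z\ran|.
\end{gather*}
Note that $I_k(r)$ is nonincreasing in $r$.

\begin{prop}\label{prop:high}
For $r\ge K_1\e$, we have
\begin{align}
N_3(r)&\le C\{I_3(r)+MR^{-1}\}\qquad\text{if }q>1,\label{eq:N3}\\
\e^2N_4(r)&\le C\big[\e^2I_4(r)+M(\om+\e^2R^{-2})+\kappa\,\om\{I_3(r)+MR^{-1}\}\big].\label{eq:N4}
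\end{align}
\end{prop}

\begin{proof}
{\it Step 1.} We derive an equation for $z$. Let $\cH=\de_0-\sum_ea_e(0)\De_e$. Put $\cM=0$ if $q\le1$, and
$$
\cM=\sum_e(Da_e(0)\cdot y)\De_e+b(0)\cdot\nabla\qquad\text{if }q>1 .
$$
Since $\cL_hP=\cL_0P$, we have
$$
\cH(w-P)=\ga+(f-\cL_0P)+\Big\{\sum_e(a_e-a_e(0))\De_e+b\cdot\nabla-c\Big\}(w-P).
$$
By (A.2), $f-\cL_0P=\ell+O(M|Y|^q)$, where $\ell$ is affine in $y$ with coefficients $O(M)$. By (A.2) and
\eqref{eq:taylor}, the last term is $\cM(w-P)+O(M(h+|Y|)^q)$. Multiplication by $\zeta$ produces
a commutator which is $O(M)$ and is supported in $Q_R\setminus Q_{R/8}$. Thus
\begin{equation}\label{eq:z}
\cH z=\zeta\ga+\zeta\ell+\cM z+F,\qquad|F|\le CM\{(h+|Y|)^q+1_{\{|Y|>R/8\}}\}1_{Q_R}.
\end{equation}

{\it Step 2.} Let $k=|\beta|\in\{3,4\}$, and let $\psi$ be as in the definition of $N_k(r)$. Then
$\lan\psi,\de^\beta z\ran=\lan\Gamma_\psi,\de^\beta\cH z\ran$. We insert \eqref{eq:z} and use \eqref{eq:Gamma},
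summing by parts in the terms with $\zeta\ga$ and $F$. This gives
\begin{align*}
|\lan\Gamma_\psi,\de^\beta(\zeta\ga)\ran|&\le CI_k(r),\\
|\lan\Gamma_\psi,\de^\beta(\zeta\ell)\ran|&\le CMR^{-k}\lan(r+|Y|)^{-n},1_{Q_R}\ran\le CMR^{2-k},\\
|\lan\Gamma_\psi,\de^\beta F\ran|&\le CM\int_\e^1s^{q+1-k}ds+CMR^{2-k}.
\end{align*}
The integral is at most $C$ if $k=3$ and $q>1$, and at most $C\om\e^{-2}$ if $k=4$. This proves \eqref{eq:N4} for
$q\le1$.

Let $q>1$ from now on. By \eqref{eq:taylor}, $|\cM z|\le CMR^{-\alpha}(h+|Y|)^{1+\alpha}1_{Q_R}$. For $k=3$,
summation by parts therefore gives $|\lan\Gamma_\psi,\de^\beta\cM z\ran|\le CM$. This proves \eqref{eq:N3}.

{\it Step 3.} It remains to treat $\cM z$ for $k=4$. Split $\beta=\beta'+\beta''$ with $|\beta'|=|\beta''|=2$. By the
Leibniz rule, $\de^{\beta''}\cM z$ is a linear combination, with bounded coefficients, of terms
$$
\de^\sigma z(Y+Z)\quad\text{and}\quad y_i\,\de_j\de^\sigma z(Y+Z),\qquad|\sigma|=3,\quad1\le i,j\le n,\quad|Z|\le Ch .
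$$
We move $\de^{\beta'}$, $\de_j$ and the translations onto the other factor. Then
$$
\lan\Gamma_\psi,\de^\beta\cM z\ran=\sum_{|\sigma|=3}\lan\Gamma^\sigma,\de^\sigma z\ran,\qquad
|\de^{\sigma'}\Gamma^\sigma(Y)|\le C(r+|Y|)^{-n-2-|\sigma'|}\quad(|\sigma'|\le3),
$$
where we have used \eqref{eq:Gamma} with $m=6$. A smooth dyadic partition of unity splits $\Gamma^\sigma$ into bounded
multiples of elements of $\cB_3(2^ir)$, $i\ge1$. At most $C\log\frac1\e$ of these pieces meet the support
of $\de^\sigma z$. By \eqref{eq:N3} and the monotonicity of $I_3$,
$$
|\lan\Gamma_\psi,\de^\beta\cM z\ran|\le C\log\tfrac1\e\,\{I_3(r)+MR^{-1}\}.
$$
Since $\e^2\log\frac1\e\le C\om$, we obtain \eqref{eq:N4}.
\end{proof}

\section{Transfer of supersolutions and the error estimate}\label{sec:5}

In Section \ref{sec:5.1}, we state the main theorem and reduce it to the construction of a supersolution.
Section \ref{sec:5.2} analyzes smoothing at a single scale. The scales are superposed in Section \ref{sec:5.3}.

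\subsection{Error estimate for \eqref{eq:scheme}}\label{sec:5.1}

\begin{thm}\label{thm:main}
Assume {\rm(A.1)} and {\rm(A.2)}. Let $u$ be the solution of {\rm(C)} with $0<q\le2$, or of {\rm(D)} with
$0<q\le1$, for data as in Section \ref{sec:1.1}. Let $u^h$ be the solution of \eqref{eq:scheme}. Then, for
$0<h\le h_0$,
$$
\sup_{\GG_h\cap\Om_T}|u^h-u|\le
\begin{cases}Ch^q,&0<q<2,\\ Ch^2\log\frac1h,&q=2.\end{cases}
$$
Here, $C$ and $h_0$ depend only on $n,\La,c_-,A,q$, and on $T$ or $\cO$.
\end{thm}

We denote the mesh size by $\e$, so that $h$ and $h'$ can stand for $0$ and $\e$ in either order. As before,
$\om=\om(\e)$.

\begin{prop}\label{prop:transfer}
There is a constant $K\ge K_1$ with the following property. Let $\e$ be small and $\{h,h'\}=\{0,\e\}$. Then there
is a smooth bounded function $W$ on $\Om_T\cap\{d\ge50K\e\}$, stationary in the case {\rm(D)}, such that
\begin{itemize}
\item[\rm(i)] $\cL_{h'}^\nu W\ge f^\nu$ for all $\nu$, where $d\ge100K\e$;
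\item[\rm(ii)] $|W-u^h|\le C\om$ at the points of $\GG_h$ where $d\ge100K\e$;
\item[\rm(iii)] $|W-g|\le C\om$ where $d\le100K\e$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Where $d\le100K\e$, both $u^0$ and $u^\e$ are within $C\om$ of $g$, by Lemma \ref{lem:bdry} and Corollary
\ref{cor:reg}. In the rest of $\Om_T$, (i), (iii) and the comparison principle for $\cL_{h'}^\nu$ give
$u^{h'}\le W+C\om$. By (ii), $u^{h'}\le u^h+C\om$ on $\GG_\e\cap\Om_T$. The two choices of $(h,h')$ give the two
inequalities.
\end{proof}

\subsection{Smoothing at one scale}\label{sec:5.2}

Lattice functions are extended in \cite{FS} by polylinear interpolation. We need four derivatives, so we use the
convolution square of that interpolation kernel. Let $B_h$ be the four-fold convolution of the uniform
probability measure on $[-\frac{h^2}2,\frac{h^2}2]\times[-\frac h2,\frac h2]^n$, and let $B_0$ be the Dirac mass.
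Let $\phi$ be the $(n+1)$-fold tensor product of a smooth even probability density which is supported in $[-1,1]$ and is
positive on $[-\frac34,\frac34]$. For $r\ge K_1\e$, put
$$
\phi_r(t,x)=r^{-n-2}\phi(t/r^2,x/r),\qquad\varphi_r=\phi_r*B_h,\qquad S_rw(X)=\lan\varphi_r(X-\cdot),w\ran .
$$
Thus $S_r$ maps functions on $\GG_h$ to smooth functions on $\R^{n+1}$. It has the following properties.
\begin{itemize}
\item[(S.1)] $\varphi_r$ is a nonnegative even tensor product supported in $Q_{2r}$, and $\varphi_r\ge c_0r^{-n-2}$ on $Q_{r/2}$.
\item[(S.2)] $S_r$ preserves affine functions and commutes with translations by elements of $\GG_h$.
\item[(S.3)] For $|\beta|\le4$, $\partial^\beta S_rw(X)=\lan\varphi_{r,\beta}(X-\cdot),\de^\beta w\ran$, where
$\varphi_{r,\beta}$ is the convolution of $\phi_r$ with a probability measure on $Q_{2h}$.
\end{itemize}
For (S.2), note that $S_r$ is polylinear interpolation followed by convolution with an even probability density.
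For (S.3), note that the derivative of a uniform density on an interval is a difference quotient of Dirac masses.

\begin{lem}\label{lem:one}
In the setting of Section \ref{sec:4.2}, let $h'\in\{0,\e\}$. For $K_1\e\le r\le4R$, define $J(r)$ by
$$
\cL_{h'}S_rw(0)-f(0)=\lan\varphi_r,\ga\ran+J(r).
$$
Then $|J(r)|\le CM$. If $r\le R/32$, we also have
\begin{equation}\label{eq:J}
|J(r)|\le C\{Mr^q+\e^2N_4(4r)+\kappa\,r^2N_3(4r)\}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:taylor}, $|\de^\beta w|\le CM$ on $Q_{10R}$ for $|\beta|\le2$, and so $\ga\le CM$ on $Q_{9R}$. The first
bound follows from (S.3).

Let $r\le R/32$, so that $z=w-P$ on $Q_{8r}$. Let $\bar\cL_h$ be the operator $\cL_h$ with all coefficients frozen
at $0$. It commutes with $S_r$ by (S.2). Hence $J(r)=J_1+J_2$, where
$$
J_1=(\bar\cL_{h'}-\bar\cL_h)S_rw(0),\qquad J_2=\lan\varphi_r,\,f-f(0)+(\bar\cL_h-\cL_h)w\ran .
$$
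Let $m_k=\max_{|\beta|=k}\sup_{Q_r}|\partial^\beta S_rw|$. Taylor's formula gives
$|J_1|\le C\e^2m_4+C\min\{\e m_2,\e^2m_3\}$, where the second term comes from the drift. Since
$\de^\beta P=0$ for $|\beta|\ge3$, (S.3) gives $m_3\le CN_3(4r)$ and $m_4\le CN_4(4r)$. Also, $m_2\le CM$. We use
$\e m_2$ if $q\le1$ and $\e^2m_3$ if $q>1$. Then $J_1$ obeys \eqref{eq:J}.

By (A.2) and \eqref{eq:taylor}, we have on $Q_{2r}$
$$
f-f(0)+(\bar\cL_h-\cL_h)w=\kappa\Big\{p\cdot y+\sum_e(Da_e(0)\cdot y)\De_ez\Big\}+O(Mr^q)
$$
for some $p\in\R^n$; the braces are absent if $q\le1$. By (S.1) and (S.2), the sum of $y_i\varphi_r$ along each
lattice line parallel to $e_i$ vanishes (the integral, if $h=0$). So $p\cdot y$ does not contribute. For the same reason,
$y_i\varphi_r=\de_i\eta$ for a function $\eta$ supported in $Q_{3r}$ with
$|\de^\beta\eta|\le C_\beta r^{-n-|\beta|}$. Summation by parts then gives
$|\lan y_i\varphi_r,\De_ez\ran|\le Cr^2N_3(4r)$. Thus $J_2$ obeys \eqref{eq:J} as well.
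\end{proof}

\subsection{Proof of Proposition \ref{prop:transfer}}\label{sec:5.3}

{\it Step 1.} (definition of the average)
Fix $\theta\in(0,q)$, with $\theta>1$ if $q>1$. The constants $K\ge K_1$ and $r_*\in(0,\frac1{10}]$ will be chosen in
Step 2. Until then, $C$ and $c_0$ do not depend on them. Let $r_j=2^jK\e$, let $j_*$ be the last index with
$r_j\le r_*$, and put
$$
\mu(s)=(r_0/s)^2+\om s^{-\theta},\qquad\mu_j=\mu(r_j).
$$
The first term of $\mu$ will absorb the truncation error. The second term will absorb the error caused by the variation of the
coefficients. Since $\theta<q$, we have for small $\e$
\begin{equation}\label{eq:mu}
1\le\mu_0\le2,\qquad\sum_{j\ge1}\mu_j\le\frac12,\qquad
\sum_{j=0}^{j_*}\mu_jr_j^2\le\sum_{j=0}^{j_*}\mu_jr_j^q\le CK^2\om .
\end{equation}

Take a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,50]$ and $\chi=1$ on $[100,\infty)$. Put
$\chi_j=\chi(d/r_j)$, so that $|\partial^\beta\chi_j|\le Cr_j^{-|\beta|}$ for $|\beta|\le2$. With $w=u^h$, define on
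$\Om_T\cap\{d\ge50r_0\}$
\begin{equation}\label{eq:V}
V=S_{r_0}w+\sum_{j=1}^{j_*}\mu_j\chi_j\,(S_{r_j}w-S_{r_0}w).
\end{equation}
This formula does not involve the control.

{\it Step 2.} (absorption of the defect)
Fix a control $\nu$ and a point $X\in\Om_T$ with $d(X)\ge100r_0$. Let $k$ be the last index $j\le j_*$ with
$d(X)\ge100r_j$, and put $R=r_k$. By Corollary \ref{cor:reg}, and since $w$ is a supersolution, we are in the setting of Section
\ref{sec:4.2} with $M=CR^{-2}d(X)^q$. We again take $X$ as the origin.

Let $\lambda_j=\mu_j\chi_j(X)$ for $1\le j\le j_*$, and $\lambda_0=1-\sum_{j\ge1}\lambda_j$. These weights are
nonnegative and have sum $1$. Moreover,
$$
\lambda_j\le\mu_j\ \text{ for all }j,\qquad\lambda_j\ge\tfrac14\mu_j\ \text{ for }j\le k,\qquad\lambda_j=0\ \text{ for }j\ge k+3 .
$$
Write $s=r_0+|Y|$. For $Y\in Q_{R/2}$, the first $j$ with $|Y|\le r_j/2$ satisfies $j\le k$ and $s/2\le r_j\le4s$.
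By (S.1) and $\ga\ge0$,
\begin{equation}\label{eq:gain}
\sum_j\lambda_j\lan\varphi_{r_j},\ga\ran\ge c_0I,\qquad I:=\lan\mu(s)s^{-n-2},\zeta\ga\ran .
\end{equation}

The indices with $r_j>R/32$ have total weight at most $C\mu(R)$. For them we use $|J(r_j)|\le CM$. For the others we use
\eqref{eq:J}, Proposition \ref{prop:high} and \eqref{eq:mu}. This yields
\begin{align*}
\sum_j\lambda_j|J(r_j)|\le{}&C\e^2I_4(r_0)+C\kappa K^2\om I_3(r_0)\\
&+CM\{\mu(R)+K^2\om+\e^2R^{-2}+\kappa K^2\om R^{-1}\}.
\end{align*}
The expression in braces is at most $CK^2\mu(R)$. On the support of $\zeta$ we have $s\le2r_*$, and therefore
$$
\e^2s^{-2}\le K^{-2}\mu(s),\qquad\kappa\,\om s^{-1}\le\kappa\,(2r_*)^{\theta-1}\mu(s).
$$
Hence
\begin{equation}\label{eq:loss}
\sum_j\lambda_j|J(r_j)|\le C\big(K^{-2}+\kappa K^2r_*^{\theta-1}\big)I+CK^2M\mu(R).
\end{equation}
We choose first $K$ large and then $r_*$ small, so that the coefficient of $I$ in \eqref{eq:loss} is at most the
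constant $c_0$ of \eqref{eq:gain}.

From now on, constants may depend on $K$ and $r_*$. By the definition of $k$, we have $d(X)\le LR$, where
$L=\max\{200,\,2r_*^{-1}\sup_{\Om_T}d\}$. Thus $M\le CR^{q-2}$. Lemma \ref{lem:one}, \eqref{eq:gain} and \eqref{eq:loss} give
\begin{equation}\label{eq:sum}
\sum_j\lambda_j\,\cL_{h'}^\nu S_{r_j}w(X)-f^\nu(X)\ge-C\mu_kr_k^{q-2}.
\end{equation}

{\it Step 3.} (the cut-off functions)
Let $\ell(y)=P(0)+DP(0)\cdot y$. By \eqref{eq:taylor}, $|w-\ell|\le CM(h+|Y|)^2$ on $Q_{10R}$. Since $S_r\ell=\ell$,
\begin{equation}\label{eq:close}
|\partial^\beta(S_{r_j}w-\ell)|\le CMr_j^{2-|\beta|}\quad\text{on }Q_{r_0},\qquad|\beta|\le2,\quad j\le k+2 .
\end{equation}
On $Q_{r_0}$, which contains the stencil of $X$, we have $\chi_j=1$ for $j<k$ and $\chi_j=0$ for $j\ge k+3$. For the
remaining indices, put $F_j=S_{r_j}w-S_{r_0}w$. The product rule and \eqref{eq:close} give
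$$
|\cL_{h'}^\nu(\chi_jF_j)(X)-\chi_j(X)\,\cL_{h'}^\nu F_j(X)|\le CM .
$$
Since $\mu_j\le\mu_k$ for these $j$, we conclude from \eqref{eq:V} and \eqref{eq:sum} that
\begin{equation}\label{eq:resid}
\cL_{h'}^\nu V(X)-f^\nu(X)\ge-C\mu_kr_k^{q-2}.
\end{equation}

{\it Step 4.} (conclusion)
Put
$$
W=V+C_4\sum_{j=0}^{j_*}\mu_jr_j^q\,\Theta_{r_j}.
$$
Recall that $d(X)\le Lr_k$. If $C_4$ is large, \eqref{eq:resid} and Lemma \ref{lem:barrier} give (i).
By \eqref{eq:mu}, $|W-V|\le C\om$.

If $X\in\GG_h$, then \eqref{eq:close} gives $|V(X)-w(X)|\le C\sum_j\lambda_jMr_j^2$. For $j\le k+2$ we have
$M\le Cr_j^{q-2}$. So this sum is at most $C\om$ by \eqref{eq:mu}, and (ii) follows.

Finally, where $d\le100r_0$ we have $V=S_{r_0}w$. There,
$$
|V-g|\le|S_{r_0}(w-g)|+|S_{r_0}g-g|\le Cr_0^q
$$
by Lemma \ref{lem:bdry} and (S.2). This is (iii). \qed

\begin{rem}\label{rem:upwind}\rm
For $q\le1$, Theorem \ref{thm:main} holds also if the drift is discretized by upwind differences. This change adds
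$-\frac h2\sum_i|b_i^\nu|\De_{e_i}$ to $\cL_h^\nu$, and the proofs of Lemmas \ref{lem:bdry} and \ref{lem:barrier}
are unaffected. By Corollary \ref{cor:reg}, $u^h$ solves the upwind scheme at a point $X$ as in Step 2 up to an
error $Chr_k^{q-2}$. It suffices to compare the upwind solution with
$u^h\pm C(h^q+h\sum_{j\le j_*}r_j^q\Theta_{r_j})$.
\end{rem}

\section{Optimality of the rates}\label{sec:6}

All examples in this section have $n=1$, $b=c=0$ and $T=1$. We first consider the exponents and then the logarithm.

\subsection{The exponents}

Take a single control, $L=\partial_x^2$, $g=0$ and $f(x)=h^q(1-\cos\frac{2\pi x}h)$. Then $\|f\|_q$ is bounded
uniformly in $h$. Since $f$ vanishes on the lattice, $u^h=0$. On the other hand, $u=h^qt+O(h^{q+2})$ for (C), and
$u=\frac12h^qx(1-x)+O(h^{q+2})$ for (D) with $\cO=(0,1)$. So the exponent $q$ in Theorem \ref{thm:main} cannot be increased.

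The ranges of $q$ cannot be enlarged either, even for fixed smooth data. For (C) with $f=0$ and $g=\cos x$, we have
$u^h-u=\frac7{12}h^2te^{-t}\cos x+O(h^4)$. For (D) with $f=2$, $g=0$ and $h^{-1}\in\Z+\frac12$, we have
$u^h-u=\frac12hx$.

\subsection{Necessity of a logarithmic factor}

\begin{prop}
There are an equation {\rm(C)} with two controls and constant coefficients, a sequence $h\to0$, and initial values
$g=g_h$ with $\|g_h\|_2\le C$, such that
$$
\mathcal E:=\sup_{\GG_h\cap\Om_1}|u^h-u|\ge c_0h^2\big(\log\tfrac1h\big)^{1/2}.
$$
\end{prop}

\begin{proof}
Take $\La=\{1,2\}$, $f=0$, and $(a_1,a_2)$ equal to $(1,0)$ or $(\frac12,\frac18)$. Both operators are $\partial_x^2$, so $u$
solves the heat equation. Since $\De_2=4\De_1+h^2\De_1^2$, the scheme reads
\begin{equation}\label{eq:ex}
\de_0u^h=\De_1u^h+\tfrac{h^2}8(\De_1^2u^h)^+ .
\end{equation}
For an integer $m\ge1$, let $h=2\pi\cdot4^{-m-2}$. Let $g$ be the $2\pi$-periodic function of mean zero determined by
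the Riesz product
$$
g''(x)={\rm Im}\prod_{j=1}^m\big(1+im^{-1/2}\cos4^jx\big).
$$
Then $|g''|\le\sqrt e$. The Fourier coefficient of $g$ at $k=4^j$, $1\le j\le m$, has modulus $\frac12m^{-1/2}k^{-2}$. All
frequencies of $g$ are smaller than $\pi/h$, so its discrete and continuous Fourier coefficients agree.

Let $[\,\cdot\,]$ denote the average over the lattice points of one period. We have $[u]=0$ and $[\De_1^2u^h]=0$.
Averaging \eqref{eq:ex} gives $\de_0[u^h]=\frac{h^2}{16}[\,|\De_1^2u^h|\,]$. Hence
\begin{equation}\label{eq:mean}
\mathcal E\ge\frac{h^4}{16}\sum_{t\in h^2\Z\cap(0,1]}[\,|\De_1^2u^h(t)|\,].
\end{equation}
Let $k=4^j$ with $1\le j\le m$, so that $kh<\frac12$. For $t\in[k^{-2},2k^{-2}]$, testing against $e^{ikx}$ gives
$$
[\,|\De_1^2u^h(t)|\,]\ge c_0k^4\big(\tfrac12e^{-2}m^{-1/2}k^{-2}-\mathcal E\big)^+ .
$$
These $m$ time intervals are disjoint, and each contains at least $\frac12(kh)^{-2}$ lattice times. By \eqref{eq:mean},
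$$
\mathcal E\ge c_0h^2\sqrt m-C\mathcal E\sum_{j=1}^m(4^jh)^2\ge c_0h^2\sqrt m-C\mathcal E .
$$
As $m$ is comparable to $\log\frac1h$, the proposition follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M.\ Avellaneda and F.-H.\ Lin, Compactness methods in the theory of homogenization,
Comm.\ Pure Appl.\ Math.\ 40 (1987), 803--847.

\bibitem{BJ} G.\ Barles and E.R.\ Jakobsen, Error bounds for monotone approximation schemes for parabolic
Hamilton--Jacobi--Bellman equations, Math.\ Comp.\ 76 (2007), 1861--1893.

\bibitem{BS} G.\ Barles and P.E.\ Souganidis, Convergence of approximation schemes for fully nonlinear second order
equations, Asymptotic Anal.\ 4 (1991), 271--283.

\bibitem{BH} M.\ Boulbrachene and M.\ Haiour, The finite element approximation of Hamilton--Jacobi--Bellman equations,
Comput.\ Math.\ Appl.\ 41 (2001), 993--1007.

\bibitem{CS} L.A.\ Caffarelli and P.E.\ Souganidis, A rate of convergence for monotone finite difference approximations to
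fully nonlinear, uniformly elliptic PDEs, Comm.\ Pure Appl.\ Math.\ 61 (2008), 1--17.

\bibitem{DK06} H.\ Dong and N.V.\ Krylov, On the rate of convergence of finite-difference approximations for Bellman
equations with constant coefficients, St.\ Petersburg Math.\ J.\ 17 (2006), 295--313.

\bibitem{DK07} H.\ Dong and N.V.\ Krylov, The rate of convergence of finite-difference approximations for parabolic Bellman
equations with Lipschitz coefficients in cylindrical domains, Appl.\ Math.\ Optim.\ 56 (2007), 37--66.

\bibitem{E} L.C.\ Evans, Classical solutions of fully nonlinear, convex, second-order elliptic equations,
Comm.\ Pure Appl.\ Math.\ 35 (1982), 333--363.

\bibitem{FS} T.\ Funaki and S.\ Sethuraman, Schauder estimate for quasilinear discrete PDEs of parabolic type,
arXiv preprint, December 2021.

\bibitem{H} D.W.\ Holtby, Higher-order estimates for fully nonlinear difference equations, I and II,
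Proc.\ Edinburgh Math.\ Soc.\ 43 (2000) and 44 (2001).

\bibitem{K82} N.V.\ Krylov, Boundedly inhomogeneous elliptic and parabolic equations,
Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.\ 46 (1982), 487--523.

\bibitem{K97} N.V.\ Krylov, On the rate of convergence of finite-difference approximations for Bellman's equations,
St.\ Petersburg Math.\ J.\ 9 (1998), 639--650.

\bibitem{K00} N.V.\ Krylov, On the rate of convergence of finite-difference approximations for Bellman's equations with
variable coefficients, Probab.\ Theory Related Fields 117 (2000), 1--16.

\bibitem{K05} N.V.\ Krylov, The rate of convergence of finite-difference approximations for Bellman equations with
Lipschitz coefficients, Appl.\ Math.\ Optim.\ 52 (2005), 365--399.

\bibitem{K14} N.V.\ Krylov, On the rate of convergence of difference approximations for uniformly nondegenerate elliptic
Bellman's equations, Appl.\ Math.\ Optim.\ 69 (2014), 431--458.

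\bibitem{KT} H.-J.\ Kuo and N.S.\ Trudinger, Discrete methods for fully nonlinear elliptic equations,
SIAM J.\ Numer.\ Anal.\ 29 (1992), 123--135.

\bibitem{MW} T.S.\ Motzkin and W.\ Wasow, On the approximation of linear elliptic differential equations by difference
equations with positive coefficients, J.\ Math.\ Physics 31 (1953), 253--259.

\bibitem{NSZ} M.\ Neilan, A.J.\ Salgado and W.\ Zhang, Numerical analysis of strongly nonlinear PDEs,
Acta Numer.\ 26 (2017), 137--303.

\bibitem{S} M.V.\ Safonov, On the classical solution of nonlinear elliptic equations of second order,
Math.\ USSR-Izv.\ 33 (1989), 597--612.

\bibitem{W} L.\ Wang, On the regularity theory of fully nonlinear parabolic equations II,
Comm.\ Pure Appl.\ Math.\ 45 (1992), 141--178.

\end{thebibliography}

\end{document}
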